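# W\*-superrigidity of left-right wreath products without geometric assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(\mathbb Z/2\mathbb Z)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$ is W\*-superrigid for every finitely generated nonamenable icc group $\Gamma$ whose finite subgroups have bounded order. For the second family of Berbec and Vaes, built from a torsion-free abelian group, no condition on finite subgroups is needed. In both statements, finite generation can be replaced by non-inner amenability.

## 1. Introduction

All groups are countable. Let $G=\Gamma\times\Gamma$ act on $I=\Gamma$ by $(g,h)\cdot i=gih^{-1}$. For abelian groups $H_0<H$, put
$$\mathcal G(H,H_0)=\Big\{x\in H^{(I)}:\sum_i x_i\in H_0\Big\}\rtimes G .$$
We consider two families:

- $W_n(\Gamma)=(\mathbb Z/n\mathbb Z)^{(I)}\rtimes G$ for $n\in\{2,3\}$;
- $W_H^0(\Gamma)=\mathcal G(H,0)$ for $H\ne0$ torsion-free abelian.

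As in [BV], a group $\mathcal G$ is *W\*-superrigid* if, for every group $\Lambda$ and every isomorphism $\pi:L\Lambda\to(L\mathcal G)^r$, we have $r=1$ and $\pi(v_s)=\omega(s)\,wu_{\delta(s)}w^*$. Here $\delta:\Lambda\to\mathcal G$ is a group isomorphism, $\omega$ is a character and $w$ is a unitary.

### Previous results

Ioana, Popa and Vaes [IPV] found the first W\*-superrigid groups. For left-right wreath products, the following is known.

- Berbec and Vaes [BV] proved that $W_n(\Gamma)$ and $W^0_H(\Gamma)$ are W\*-superrigid in two cases. In the first, $\Gamma$ is a nonamenable free product of two nontrivial groups. In the second, $\Gamma$ is nonamenable, icc, weakly amenable and biexact, and its finite subgroups have bounded order.
- Berbec [Be] treated $W_n(\Gamma)$ for certain amalgams and HNN extensions over malnormal subgroups. He also treated weakly amenable icc groups with positive first $\ell^2$-Betti number and finite subgroups of bounded order.
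- Chifan, Diaz-Arias and Drimbe [CDD] allowed nonabelian base groups. Donvil and Vaes [DV] allowed cocycle twists and virtual isomorphisms. Both assume that $\Gamma$ is weakly amenable and biexact.

Each of these results requires a form of negative curvature of $\Gamma$. Berbec and Vaes expected W\*-superrigidity to hold for most nonamenable icc groups $\Gamma$. We confirm this expectation.

### New results

Write $C_\Gamma(F)$ for the centralizer of $F$, and consider two algebraic conditions.

**(F)** Every finite index subgroup of $\Gamma$ contains a finite set $F$ with $C_\Gamma(F)=\{e\}$.

**(B)** There is $\kappa\geq1$ such that, for every finite $F\subset\Gamma$ with $|F|\ge\kappa$, either $C_\Gamma(F)$ is amenable or $C_\Gamma(C_\Gamma(F))$ is infinite.

Condition (F) implies that $\Gamma$ is icc. It holds for every finitely generated icc group: take a generating set of the subgroup. It also holds for every non-inner amenable group. Indeed, a finite index subgroup violating (F) fixes a mean on $\Gamma\setminus\{e\}$ under conjugation, and averaging over cosets gives a $\Gamma$-invariant mean.

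Condition (B) holds whenever the finite subgroups of $\Gamma$ have bounded order, because $F\subset C_\Gamma(C_\Gamma(F))$.

**Theorem A.** *Let $\Gamma$ be a nonamenable group satisfying (F).*

1. *$W^0_H(\Gamma)$ is W\*-superrigid for every nontrivial torsion-free abelian group $H$.*
2. *If $\Gamma$ also satisfies (B), then $W_2(\Gamma)$ and $W_3(\Gamma)$ are W\*-superrigid.*

Amenable icc groups are never W\*-superrigid [Co], so we obtain a characterization.

**Corollary B.** *Let $\Gamma$ be an infinite finitely generated icc group. Then $W_H^0(\Gamma)$ is W\*-superrigid if and only if $\Gamma$ is nonamenable. If the finite subgroups of $\Gamma$ have bounded order, the same holds for $W_2(\Gamma)$ and $W_3(\Gamma)$.*

Part 1 of Theorem A covers all infinite icc property (T) groups. It also covers all icc acylindrically hyperbolic groups, since these are not inner amenable [DGO]. Both parts cover:

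- every finitely generated nonamenable icc linear group in characteristic zero, such as $\mathrm{PSL}_n(\mathbb Z)$, $\mathbb F_2\times\mathbb F_2$ and $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$;
- mapping class groups of closed surfaces of genus at least 3;
- inner amenable examples such as $\mathbb F_2\wr\mathbb Z$.

No rigidity of $L\Gamma$ itself is used. Such rigidity holds for some property (T) groups [CIOS] and fails for others [Zh].

Condition (F) cannot simply be replaced by the icc property, by [BV, Remark 6.2]. I do not know whether (B) can be dropped. In particular, for $W_n(\Gamma)$ we do not recover those free products, amalgams and HNN extensions in [BV, Be] that fail (B).

We prove the following extension of [BV, Theorem 8.1].

**Theorem C.** *Let $\Gamma$ be nonamenable and satisfy (F). Let $H\neq0$ be abelian and let $H_0<H$, with $H/H_0$ trivial or torsion-free. If $H$ is finite, assume (B). Let $\pi:L\Lambda\to L(\mathcal G(H,H_0))^r$ be an isomorphism.*

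*Then $r=1$, and $\Lambda\cong\mathcal G(H',H_0')$ for abelian groups $H_0'<H'$ with $|H'_0|=|H_0|$ and $H'/H_0'\cong H/H_0$. Up to this group isomorphism, a character and an inner automorphism, $\pi$ is induced by $\theta^{\otimes I}$. Here $\theta:LH'\to LH$ is a trace preserving isomorphism that intertwines the actions of $\widehat{H'/H_0'}\cong\widehat{H/H_0}$.*

Theorem A follows as at the end of [BV]. In its two cases, every such $\theta$ is given by a group isomorphism and a character.

### Method

As in [IPV, BV], we study the comultiplication of the unknown group $\Lambda$. Two new arguments replace the geometric hypotheses.

1. In an abelian algebra normalized by the image of $\mathcal G(H,H_0)$, bounded lamp length forces bounded Fourier support in $G$ (Proposition 3.4).
2. A diffuse algebra commuting with a stabilizer allows us to transport $\ell^\infty(I)$ equivariantly through the comultiplication (Proposition 5.1). This gives spectral gap even when stabilizers are large.

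## 2. Preliminaries

### Notation

Fix the data of Theorem C. Put $\Gamma_1=\Gamma\times\{e\}$ and $\Gamma_2=\{e\}\times\Gamma$. Write
$$\mathcal H=H^{(I)},\qquad \mathcal G=\mathcal H\rtimes G,\qquad \mathcal G_0=\mathcal G(H,H_0)=\mathcal H_0\rtimes G,$$
and put $A=L\mathcal H$, $A_0=L\mathcal H_0$, $M=L\mathcal G$ and $M_0=L\mathcal G_0$. From now on, $\omega$ is a free ultrafilter on $\mathbb N$. We write $\operatorname{Stab}F$ for the pointwise stabilizer of $F$.

Identify $L\Lambda=pM_d(M_0)p$, where $p$ has trace $r$. Put $\mathcal Q=pM_d(M)p$ and $\mathcal M=\mathcal Q\bar\otimes M$. Let $\Delta_\Lambda(v_s)=v_s\otimes v_s$, and let
$$\Delta:M_0\to L\Lambda\bar\otimes M_0\subset\mathcal M$$
be the amplified comultiplication, which we apply entrywise to matrices. By [BV, Remark 4.2], there is $Z\in L\Lambda\bar\otimes M_d(M_0)$ with
$$Z^*Z=\Delta(p),\qquad ZZ^*=1\otimes p,\qquad \Delta_\Lambda(b)=Z\Delta(b)Z^*\quad(b\in L\Lambda).$$
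Choose finitely many columns $w_l\in pM_{d,1}(M_0)$ with $\sum_lw_l^*w_l=1$, and put $Z_l=Z\Delta(w_l)$. For $a\in M_0$,
$$\sum_m\Delta_\Lambda(w_law_m^*)Z_m=Z_l\Delta(a),\qquad \sum_lZ_l^*Z_l=1.\tag{2.1}$$
When $r=1$, one can take $d=1$ and $p=Z=w_1=1$.

View $\mathcal M$ as a corner of $M_d(M\bar\otimes M)$. Since $\Delta_\Lambda$ is flip invariant, the flip of $\Delta$ is conjugate to $\Delta$ by a partial isometry. We refer to this as *symmetry*. Finally, put
$$C=\Delta(A_0)'\cap\mathcal M .$$

### Short and tight sets

Fix a proper length function $\ell:H\to\mathbb N$ that vanishes only at $0$. For $y=xg\in\mathcal G$, put $|y|=\sum_i\ell(x_i)$. Write $b\in\mathcal M$ as $\sum_yb_y\otimes u_y$ with $b_y\in\mathcal Q$. For $T\subset\mathcal G$, let $P_T$ be the corresponding Fourier projection. Abbreviate $P_L=P_{\{|y|\le L\}}$.

- A bounded set $\mathcal S\subset\mathcal M$ is **short** if $\sup_{b\in\mathcal S}\|b-P_Lb\|_2\to0$ as $L\to\infty$.
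- It is **tight** if $\sup_{b\in\mathcal S}\|b-P_{\mathcal HK}b\|_2\to0$ as the finite set $K$ increases to $G$.
- A bounded sequence $(b_n)$ **escapes** if $\|P_Lb_n\|_2\to0$ for every $L$.

These properties are preserved by sums and adjoints. By Kaplansky density, they are also preserved by left and right multiplication by a fixed element. We use the same terms for matrices and for other generalized wreath products with base $H$.

Let $(E_k)$ be a Følner sequence in $H$. Define probability measures $\mu_k$ on $\widehat H$ by
$$\hat\mu_k(h)=(1-1/k)\,|E_k\cap(E_k+h)|/|E_k|\qquad(h\ne0).$$
Put $\phi_k(xg)=\prod_i\hat\mu_k(x_i)\in[0,1]$. Then $\phi_k\to1$ uniformly on sets of bounded length. For fixed $k$, we have $\phi_k(y)\to0$ as $|y|\to\infty$.

Let $\widetilde{\mathcal M}_k=\mathcal Q\bar\otimes(L^\infty(\widehat H^I,\mu_k^I)\rtimes\mathcal G)$, where $\mathcal G$ acts through $G$. View $x\in\mathcal H$ as a function $\hat x$ on $\widehat H^I$. The formula $\alpha_k(a\otimes u_{xg})=a\otimes\hat xu_{xg}$ defines a trace preserving homomorphism $\mathcal M\to\widetilde{\mathcal M}_k$, and
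$$\|\alpha_k(b)-b\|_2^2=2\sum_y(1-\phi_k(y))\|b_y\|_2^2 .$$
So a bounded set is short exactly when $\alpha_k\to\mathrm{id}$ uniformly on it. In particular, *the product of two short sets is short*.

We also write $\phi_k$ for the Fourier multiplier $E_{\mathcal M}\circ\alpha_k$. It maps bounded sets to short sets.

### Results that we quote

We use Popa's intertwining relation $\prec$ and its standard characterizations [Po1, I, Theorem 2.1 and Corollary 2.3], as well as the following two facts.

**(I1)** Suppose $P\prec D$. Then there are a nonzero projection $f\in M_m(D)$, a normal unital homomorphism $\theta:P\to fM_m(D)f$ and a matrix $v=1_Pvf$ such that $bv=v\theta(b)$ and $E_D(v^*v)=f$. Thus $\theta(b)=E_D(v^*bv)$. If moreover $\theta(P)\prec_D D_1$, then $P\prec D_1$.

**(I2)** Let a group $S$ act on a countable set $I'$, and let $N$ be tracial. Let $P$ be a subalgebra of a corner of $N\bar\otimes L(H^{(I')}\rtimes S)$ that is generated by a short group of unitaries. If $P\not\prec N\bar\otimes L(H^{(I')}\rtimes\operatorname{Stab}i)$ for all $i\in I'$, then $P\prec N\bar\otimes LS$.

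Statement (I2) is proved in the first part of the proof of [BV, Theorem 3.3], following [IPV, Theorem 4.2]. Shortness implies the uniform convergence of the tensor length deformation required there. The factoriality assumptions of that theorem serve only to upgrade $\prec$ to a conjugacy.

**Reduction theorem** (Berbec–Vaes). *Assume that $\Gamma$ is nonamenable and icc, and that $M_0'\cap M^\omega=\mathbb C1$. Then*
$$\Delta(M_0)'\cap\mathcal M=\mathbb C1.\tag{2.2}$$
*The conclusion of Theorem C holds if, in addition,*

- **(a)** *$\{\Delta(u_g):g\in G\}$ is short, and*
- **(b)** *$C\prec\mathcal Q\bar\otimes A$.*

This is contained in [BV, Section 8]. There, the geometric hypotheses on $\Gamma$ are used only to obtain $M_0'\cap M^\omega=\mathbb C1$ and in Lemmas 8.5, 8.6, 8.8 and 8.10. Formula (2.2) is Lemma 8.4. By (2.2), [BV, Lemma 2.2] and symmetry, (b) gives $C\prec^fA\bar\otimes A$. This is the conclusion of Lemma 8.10, and it implies that of Lemma 8.6. Lemmas 8.5 and 8.8 serve only to prove these two lemmas and the uniform convergence of the tensor length deformation on the $\Delta(u_g)$, which follows from (a). The rest of that section applies unchanged. Berbec [Be] uses the same reduction.

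We now check the standing assumption. The rest of the paper proves (a) and (b).

**Lemma 2.1.** $M_0'\cap M^\omega=\mathbb C1$.

*Proof.* We argue as in [BV, Proposition 6.1]. Let $(\xi_n)$ be a bounded, asymptotically $\operatorname{Ad}\mathcal G_0$-invariant sequence in $\ell^2\mathcal G$. The nonamenable group $\Gamma_1$ acts by conjugation on $\mathcal G\setminus G$ with finite stabilizers, so $\xi_n$ concentrates on $G$.

For $x\in\mathcal H_0$ and $g\in G$, we have $xgx^{-1}\in G$ only if $g\cdot x=x$. Hence $\xi_n$ concentrates on the stabilizer of any finite subset of $\mathcal H_0$. Take a finite set $F\ni e$ with $|F|\ge3$ and $C_\Gamma(F)=\{e\}$. For each two-point subset of $F$, choose an element of $\mathcal H_0$ with that support. These elements have trivial common stabilizer. ∎

**Lemma 2.2.**

1. *If $a_n\in M_0$ is bounded and tends weakly to $0$, then $\|E_{\mathcal Q}(b\Delta(a_n)b')\|_2\to0$ for all $b,b'\in\mathcal M$.*
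2. *There are finitely many $t_j\in L\Lambda\bar\otimes M_0$ with $\sum_jt_jt_j^*=1$ and the following property. Let $\pi_1,\pi_2:M_0\to\mathcal R$ be normal unital homomorphisms into a von Neumann algebra, applied in the second leg. Suppose $T\in\mathcal Q\bar\otimes\mathcal R$ satisfies $\pi_1(\Delta(a))T=T\pi_2(\Delta(a))$ for all $a\in M_0$. Then*
$$T_0=(\tau\otimes\mathrm{id})\Big(\sum_j\pi_1(t_j)T\pi_2(t_j)^*\Big)$$
*satisfies $\pi_1(a)T_0=T_0\pi_2(a)$ for all $a\in M_0$.*

*Proof.* (1) Let $x_n=\sum_s x_n(s)v_s$ be bounded and weakly null in $L\Lambda$. For $b,b'\in M_d(M)$,
$$\|(\mathrm{id}\otimes\tau)((1\otimes b)\Delta_\Lambda(x_n)(1\otimes b'))\|_2^2=\sum_s|x_n(s)|^2|\tau(bv_sb')|^2\to0 .$$
By (2.1), $\Delta(a_n)=\sum_{l,m} Z_l^*\Delta_\Lambda(w_la_nw_m^*)Z_m$. The claim follows by approximation with elementary tensors.

(2) The matrix $T'=\pi_1(Z)T\pi_2(Z)^*$ satisfies $(v_s\otimes\pi_1(v_s))T'=T'(v_s\otimes\pi_2(v_s))$. Since $\tau$ is a trace, $T''=(\tau\otimes\mathrm{id})(T')$ satisfies $\pi_1(b)T''=T''\pi_2(b)$ for all $b\in L\Lambda$. Taking $b=w_maw_l^*$ shows that $\sum_l\pi_1(w_l)^*T''\pi_2(w_l)$ intertwines $\pi_2$ and $\pi_1$ on $M_0$. So we can take for the $t_j$ the entries of the rows $(1\otimes w_l^*)Z$. ∎

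## 3. Short sets in abelian algebras are tight

For a countable $G$-set $J$, let
$$\mathcal N_J=\mathcal Q\bar\otimes(\ell^\infty(J)\rtimes\mathcal G)\supset\mathcal M .$$
Write $1_F$ and $1_j$ for indicator functions on $J$. The algebra $\mathcal N_J$ has a canonical semifinite trace, with $\operatorname{Tr}(1_jb)=\tau(b)$ for $b\in\mathcal M$. For $J=G/S$, it is the basic construction of $\mathcal Q\bar\otimes(A\rtimes S)\subset\mathcal M$.

In this section, $J$ is transitive and both $\Gamma_1$ and $\Gamma_2$ act freely on $J$. Examples are $J=I$ and $J=G$.

For an ultrafilter $\mathfrak x$ on $\mathcal U(\mathcal M)$, define
$$\Phi_{\mathfrak x}(T)=\lim_{X\to\mathfrak x}XTX^*\ \ \text{(weakly)},\qquad z_{\mathfrak x}=\sup_{F\subset J\text{ finite}}\Phi_{\mathfrak x}(1_F)\in\mathcal N_J .$$
The map $\Phi_{\mathfrak x}$ is contractive for the norm of $L^2(\mathcal N_J)$. Approximating $T$ by $1_FT1_F$ therefore gives
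$$\Phi_{\mathfrak x}(T)\le z_{\mathfrak x}\qquad\text{if }0\le T\le1\text{ and }T\in L^2(\mathcal N_J).\tag{3.1}$$
For $b\in\mathcal M$, let $\nu_b$ be the measure on $G$ given by $\nu_b(g)=\|P_{\mathcal Hg}b\|_2^2$. Then
$$\operatorname{Tr}(1_jb^*z_{\mathfrak x}b1_j)=\sup_F\lim_{X\to\mathfrak x}\nu_{X^*b}\{g:gj\in F\}.\tag{3.2}$$

When $J=G$, we write $q_{\mathfrak x}$ instead of $z_{\mathfrak x}$. This element is fixed by the automorphisms of $\mathcal N_G$ induced by right translations, so $q_{\mathfrak x}\in\mathcal M$. By (3.2), a set of unitaries is tight if $q_{\mathfrak x}=1$ for every ultrafilter $\mathfrak x$ containing it.

Fix a symmetric probability measure $\rho$ on $\Gamma=\Gamma_1$ with full support. If $\Sigma<\Gamma$ has infinite index, the operator defined by $\rho$ on $\ell^2(\Gamma/\Sigma)$ has neither $1$ nor $-1$ as an eigenvalue. Hence $\rho^{*k}(\Sigma\gamma)\to0$ for all $\gamma$. Fix $j_0\in J$ and define a state on $\mathcal N_J$ by
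$$\varphi(T)=\lim_{k\to\omega}\sum_{\gamma\in\Gamma_1}\rho^{*k}(\gamma)\operatorname{Tr}(1_{\gamma j_0}T1_{\gamma j_0}).$$
It restricts to $\tau$ on $\mathcal M$, and $\varphi\circ(\tau\otimes\mathrm{id})=\varphi$.

**Lemma 3.1.** *For all $\mathfrak x$ and all $b\in\mathcal M$, we have $\varphi(b^*z_{\mathfrak x}b)=\tau(b^*q_{\mathfrak x}b)$.*

*Proof.* Let $\nu=\lim_{X\to\mathfrak x}\nu_{X^*b}$, a finite measure on the Stone–Čech compactification $\beta G$. For $\mathfrak u\in\beta G$, call a function on $G$ *$\mathfrak u$-constant* if it is constant on a member of $\mathfrak u$. Let $U_\gamma\supset G$ be the open set of those $\mathfrak u$ for which $g\mapsto g\gamma j_0$ is $\mathfrak u$-constant. By (3.2),
$$\operatorname{Tr}(1_{\gamma j_0}b^*z_{\mathfrak x}b1_{\gamma j_0})=\nu(U_\gamma),\qquad \tau(b^*q_{\mathfrak x}b)=\nu(G).$$
By dominated convergence, it suffices to prove the following: for nonprincipal $\mathfrak u$, the set $\{\gamma:\mathfrak u\in U_\gamma\}$ lies in a coset of an infinite index subgroup.

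Write $g=(g_1,g_2)$. Let $\Sigma$ be the subgroup of those $\gamma\in\Gamma$ for which $g_1\gamma g_1^{-1}$ is $\mathfrak u$-constant. Suppose $\mathfrak u\in U_{\gamma_0}\cap U_\gamma$. We have
$$g\gamma j_0=(g_1\gamma\gamma_0^{-1}g_1^{-1},e)\,g\gamma_0j_0 ,$$
so freeness of $\Gamma_1$ gives $\gamma\in\Sigma\gamma_0$.

If $\Sigma$ had finite index, then $g_1$ would be $\mathfrak u$-constant by (F). Since $g\gamma_0j_0$ is $\mathfrak u$-constant and $\Gamma_2$ acts freely, $g_2$ would be $\mathfrak u$-constant too. Then $\mathfrak u$ would be principal. ∎

**Lemma 3.2.** *Suppose $z\in\mathcal N_J^+$ commutes with $\Delta(M_0)$ and $\varphi(b^*zb)=0$ for all $b\in\mathcal M$. Then $z=0$.*

*Proof.* By Lemma 2.2, $z_0=(\tau\otimes\mathrm{id})(\sum_l t_lzt_l^*)$ commutes with $LG$. So $\operatorname{Tr}(1_jz_01_j)$ does not depend on $j$, and it equals $\varphi(z_0)=0$. Thus $zt_l^*=0$ for all $l$.

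The weakly closed right ideal $\{b\in\mathcal M:zb=0\}$ is therefore nonzero. It is invariant under left multiplication by $\Delta(M_0)$, so it equals $\mathcal M$ by (2.2). ∎

**Proposition 3.3.** *Let $P\subset\mathcal M$ be a von Neumann subalgebra normalized by all $\Delta(u_y)$, $y\in\mathcal G_0$. Let $S<G$ intersect $\Gamma_1$ and $\Gamma_2$ trivially. If $P\prec\mathcal Q\bar\otimes(A\rtimes S)$, then $P\prec\mathcal Q\bar\otimes A$.*

*Proof.* Take $J=G/S$. The finite trace projections in $P'\cap\mathcal N_J$ form an upward directed set. Its supremum $z$ is nonzero and commutes with $\Delta(M_0)$.

If $P\not\prec\mathcal Q\bar\otimes A$, there is an ultrafilter $\mathfrak x$ on $\mathcal U(P)$ with $q_{\mathfrak x}=0$. By (3.1), $z\le z_{\mathfrak x}$. Lemmas 3.1 and 3.2 then give $z=0$, a contradiction. ∎

**Proposition 3.4.** *Let $B\subset\mathcal M$ be an abelian von Neumann subalgebra normalized by all $\Delta(u_y)$, $y\in\mathcal G_0$. Every short subset of $\mathcal U(B)$ is tight.*

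*Proof.* Call an ultrafilter on $\mathcal U(B)$ *short* if it contains a short set. In this proof, $\mathfrak x$ and $\mathfrak y$ range over the short ultrafilters. We must show that $q_{\mathfrak x}=1$.

**Step 1: a dichotomy.** Define $\mathfrak{xy}$ by $\lim_{\mathfrak{xy}}F=\lim_{X\to\mathfrak x}\lim_{Y\to\mathfrak y}F(XY)$. This ultrafilter is short, and $\Phi_{\mathfrak{xy}}=\Phi_{\mathfrak x}\Phi_{\mathfrak y}$. On $L^2(\mathcal N_J)$, the operators $\Phi_{\mathfrak x}$ lie in the abelian von Neumann algebra generated by $\operatorname{Ad}\mathcal U(B)$, so they commute. By (3.1),
$$z_{\mathfrak{xy}}\le z_{\mathfrak x}\qquad\text{and}\qquad z_{\mathfrak{xy}}\le z_{\mathfrak y}.$$
The family $(z_{\mathfrak x})$ is therefore downward directed. For $V=\Delta(u_y)$, (3.1) also gives $z_{V\mathfrak xV^*}=Vz_{\mathfrak x}V^*$. So $\inf z_{\mathfrak x}$ commutes with $\Delta(M_0)$. For $J=G$, (2.2) shows that $\inf q_{\mathfrak x}=\lambda1$ for some $\lambda\geq0$.

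Put $h=\lim_{X\to\mathfrak x}X^*1_eX\in\mathcal N_G^+$. Then $\operatorname{Tr}(h)=\tau(q_{\mathfrak x})$ and
$$\lambda\le\tau(q_{\mathfrak{xy}})=\sup_K\operatorname{Tr}(h\,\Phi_{\mathfrak y}(1_K))=\operatorname{Tr}(hq_{\mathfrak y}).$$
Taking the infimum over $\mathfrak y$ gives $\lambda\le\lambda\tau(q_{\mathfrak x})$. If $\lambda>0$, we are done.

Assume that $\lambda=0$. We derive a contradiction in $\mathcal N=\mathcal N_I$. By Lemma 3.1,
$$\inf_{\mathfrak x}\varphi(b^*z_{\mathfrak x}b)=0\qquad(b\in\mathcal M).\tag{3.3}$$
By Lemma 3.2, $\inf z_{\mathfrak x}=0$. So there is a sequence $(\mathfrak y_n)$ with $z_{\mathfrak y_n}\to0$ strongly.

**Step 2: a cocycle.** Fix a nontrivial character $\chi$ of $H$. Let $\beta$ be the trace preserving automorphism of $\mathcal N$ that fixes $\mathcal Q\bar\otimes\ell^\infty(I)$ and multiplies $u_{xg}$ on the left by the function $i\mapsto\chi(x_i)$. For $X\in\mathcal U(\mathcal M)$, put
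$$c(X)=\beta(X)X^*-1,\qquad \Psi_X(T)=\beta(X)TX^* .$$
Then $c(XY)=c(X)+\Psi_X(c(Y))$. Denote the weak limits along $\mathfrak x$ by $c_{\mathfrak x}$ and $\Psi_{\mathfrak x}(T)$.

Let $\|T\|_*$ be the supremum of $|\langle T\xi,\eta\rangle|$ over all $\xi,\eta\in L^2(\mathcal N)$ that satisfy
$$\|b\xi\|\le\|b\|_2\quad\text{and}\quad\|\beta(b)\eta\|\le\|b\|_2\qquad\text{for all }b\in\mathcal M .$$
The vectors $1_ia$, with $a$ in the unit ball of $\mathcal M$, satisfy both conditions and are total. So on bounded sets, convergence in $\|\cdot\|_*$ implies weak convergence. The norm $\|\cdot\|_*$ is weakly lower semicontinuous and invariant under every $\Psi_X$.

Let $\mathcal K\subset\mathcal N$ be the $\|\cdot\|_*$-closure of $\{T\in\mathcal N\cap L^2(\mathcal N):\|T\|\le2\}$. For $T\in\mathcal K$, $\xi\in L^2(\mathcal N)$ and $a,b\in\mathcal M$, we have
$$\|\Psi_{\mathfrak x}(T)\xi\|\le2\|z_{\mathfrak x}^{1/2}\xi\|,\qquad\varphi(\beta(a)^*Tb)=0 .\tag{3.4}$$
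Both statements pass to $\|\cdot\|_*$-limits, so we may assume that $T\in L^2(\mathcal N)$ and $\|T\|\le2$. The first then follows from $\Psi_X(T)^*\Psi_X(T)=XT^*TX^*$ and (3.1). The second holds because $\|Tb1_i\|_2\to0$ as $i\to\infty$.

Next, $\mathcal K$ contains every $c(X)$ and every $c_{\mathfrak x}$. To see this, put $T_k(X)=(\beta(\phi_k(X))-\phi_k(X))X^*$. Then
$$\|T_k(X)\|\le2,\qquad\|T_k(X)\|_2^2\le4\sup_n n(1-1/k)^{2n},\qquad\|c(X)-T_k(X)\|_*\le2\|X-\phi_k(X)\|_2 .$$
The last quantity tends to $0$ uniformly on short sets. All three bounds pass to weak limits along $\mathfrak x$.

**Step 3: an intertwiner.** Since $B$ is abelian,
$$c(X)-c(Y)=\Psi_Y(c(X))-\Psi_X(c(Y))\qquad(X,Y\in\mathcal U(B)).$$
Let first $Y\to\mathfrak y$ and then $X\to\mathfrak x$. Applying (3.4) to $c(X)$ and to $c_{\mathfrak y}$ gives
$$\|(c_{\mathfrak x}-c_{\mathfrak y})\xi\|\le2\|z_{\mathfrak x}^{1/2}\xi\|+2\|z_{\mathfrak y}^{1/2}\xi\| .$$
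So $c_{\mathfrak y_n}$ converges strongly to some $c_\infty\in\mathcal N$, and
$$\|(c_\infty-c_{\mathfrak x})\xi\|\le2\|z_{\mathfrak x}^{1/2}\xi\|\qquad\text{for all }\mathfrak x,\ \xi .\tag{3.5}$$

Let $V=\Delta(u_y)$ with $y\in\mathcal G_0$, and put $\mathfrak y_n'=V\mathfrak y_nV^*$. The cocycle identity for $VY=(VYV^*)V$ gives
$$c(V)+\Psi_V(c_{\mathfrak y_n})=c_{\mathfrak y_n'}+\Psi_{\mathfrak y'_n}(c(V)).$$
Since $z_{\mathfrak y_n'}\to0$, (3.4) and (3.5) yield $c(V)+\Psi_V(c_\infty)=c_\infty$. Hence $W=1+c_\infty$ satisfies
$$\beta(\Delta(a))W=W\Delta(a)\qquad(a\in M_0).$$

By (3.3), (3.4) and (3.5), $\varphi(\beta(a)^*c_\infty b)=0$ for all $a,b\in\mathcal M$. Moreover, $\|(\beta(a)-a)1_i\|_2\to0$ as $i\to\infty$. Therefore $\varphi(\beta(a)^*Wb)=\tau(a^*b)$. Lemma 2.2 now produces $W_0\in\ell^\infty(I)\rtimes\mathcal G$ with
$$\beta(a)W_0=W_0a\quad(a\in M_0),\qquad\varphi(W_0)=\sum_j\tau(t_jt_j^*)=1 .$$

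**Step 4: there is no such $W_0$.** The element $W_0$ commutes with $LG$. So the vector $W_01_e$ is fixed under conjugation by the diagonal subgroup of $G$. It lies in the closed span of the orthonormal vectors $u_y1_e$, $y\in\mathcal G$, and this subgroup permutes them. Since $\Gamma$ is icc, the orbit of $y$ is finite only if $y\in\mathcal H$ is supported in $\{e\}$.

Hence $W_01_e=b1_e$ for some $b\in A$. Choose $x\in\mathcal H_0$ with $\chi(x_e)\ne1$. The relation $\beta(u_x)W_01_e=W_0u_x1_e$ gives $\chi(x_e)b=b$, so $b=0$. By $G$-invariance, $W_0=0$. This contradicts $\varphi(W_0)=1$. ∎

## 4. Escaping sequences

**Proposition 4.1.** *Every diffuse von Neumann subalgebra $R\subset A_0$ contains unitaries $a_n$ such that $\Delta(a_n)$ escapes.*

*Proof.* Suppose not. Then there are $L$ and $\delta>0$ with $\|P_LX\|_2\ge\delta$ for all $X\in\mathcal U:=\Delta(\mathcal U(R))$.

**Step 1: a corner of $\mathcal U$ is short.** Choose $k$ with $\phi_k\ge1/2$ on $\{|y|\le L\}$. Then $\tau(\alpha_k(X)X^*)\ge\delta^2/2$ for $X\in\mathcal U$. Let $w$ be the element of minimal $2$-norm in the closed convex hull of the $\alpha_k(X)X^*$. It is a nonzero contraction, and $\alpha_k(X)w=wX$. With $h=E_{\mathcal M}(w^*w)\neq0$, we get
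$$hX=E_{\mathcal M}(w^*\alpha_k(X)w).$$
By Kaplansky density, $w$ is a $2$-norm limit of contractions of the form $w'=\sum_j\alpha_k(a_j)b_j$, with $a_j,b_j\in\mathcal M$. For each such $w'$, the elements
$$E_{\mathcal M}(w'^*\alpha_k(X)w')=\sum_{i,j}b_i^*\phi_k(a_i^*Xa_j)b_j\qquad(X\in\mathcal U)$$
form a short set. So $h\,\mathcal U$ is short.

The set $\{b\in\mathcal M:b\,\mathcal U\text{ is short}\}$ is thus a nonzero left ideal, and its unit ball is $2$-norm closed. It equals $\mathcal Mz$ for a projection $z\neq0$. It is invariant under right multiplication by $C$, so $z$ commutes with $C$. Since $\Delta(A_0)\subset C$, we get $z\in\mathcal Z(C)$.

Apply Proposition 3.4 to $B=\mathcal Z(C)$ and the unitaries $zX+1-z$. It shows that $z\,\mathcal U$ is tight, so $z\Delta(R)\prec\mathcal Q\bar\otimes A$. By (I1), we obtain a unital homomorphism
$$\theta:R\to f(N\bar\otimes A)f,\qquad N=M_m(\mathcal Q),\qquad\theta(a)=E_{\mathcal Q\bar\otimes A}(v^*z\Delta(a)v).$$
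The set $\theta(\mathcal U(R))$ is short.

**Step 2: long products.** This is a variant of an argument in [Io1]. Normalize the trace of $N$. For $F\subset I$, let $E_F$ be the conditional expectation onto $N\bar\otimes L(H^{(F)})$. Take weakly null unitaries $u_n\in R$ and put $X_n=\theta(u_n)$. By Lemma 2.2(1) and shortness, $\|E_FX_n\|_2\to0$ for every finite $F$.

Fix $k$ such that $\|P_{k-1}\theta(u)\|_2\ge\|f\|_2/2$ for all $u\in\mathcal U(R)$. Let $\varepsilon>0$, and choose $L$ with $\|X_n-P_LX_n\|_2<\varepsilon$ for all $n$. The numbers
$$m_n(i)=\|(1-E_{I\setminus\{i\}})P_LX_n\|_2^2$$
satisfy $\sum_im_n(i)\le L$. Pass to a subsequence along which $m_n$ converges pointwise to a summable function. Choose a finite set $F_0$ outside which this function has sum less than $\varepsilon^2$.

Choose inductively indices $n_j$ and finite sets $F_j\supset F_{j-1}$, for $1\le j\le k$, such that
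$$\|E_{F_0}X_{n_j}\|_2<\varepsilon,\qquad\sum_{i\in F_{j-1}\setminus F_0}m_{n_j}(i)<\varepsilon^2,\qquad\sum_{i\notin F_j}m_{n_j}(i)<\varepsilon^2 .$$
The sets $D_j=F_j\setminus F_{j-1}$ are disjoint. The contraction $X_j'=E_{F_0\cup D_j}X_{n_j}$ is within $3\varepsilon$ of $X_{n_j}$ in $2$-norm. Also,
$$E_{I\setminus D_j}(X_1'\cdots X_k')=X_1'\cdots X'_{j-1}\,(E_{F_0}X_{n_j})\,X'_{j+1}\cdots X_k' .$$
So $Y=X_{n_1}\cdots X_{n_k}\in\theta(\mathcal U(R))$ satisfies $\|E_{I\setminus D_j}Y\|_2\le(3k+1)\varepsilon$ for each $j$.

A configuration of length at most $k-1$ vanishes on some $D_j$. Hence $\|P_{k-1}Y\|_2^2\le k(3k+1)^2\varepsilon^2$. For small $\varepsilon$, this contradicts the choice of $k$. ∎

## 5. Spectral gap through the comultiplication

Define $\kappa$ as follows.

- If $H_0$ is infinite, $\kappa=1$.
- If $H_0$ is finite and $H$ is infinite, $\kappa=2$.
- If $H$ is finite, so that $H_0=H$, then $\kappa$ is the constant in (B).

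The next proof uses functions that are asymptotically right invariant. These come from Ozawa's work on wreath products [BO, Section 15.3]; see [DKP] for a von Neumann algebraic version. The use of a commutant to extract information from the comultiplication is inspired by [Io3].

**Proposition 5.1.** *Let $F\subset I$ be finite with $|F|\ge\kappa$, and put $S=\operatorname{Stab}F$. There is a unital positive map $\Xi:\ell^\infty(I)\to\mathcal N_{G/S}$ such that*
$$\Xi(g\cdot f)=\Delta(u_g)\,\Xi(f)\,\Delta(u_g)^*\qquad(g\in G).$$

*Proof.* Put $D=A_0\rtimes S$, $\mathcal R=\ell^\infty(G/S)\rtimes\mathcal G_0=\langle M_0,e_D\rangle$ and $\mathcal R^r=pM_d(\mathcal R)p$.

**Step 1: reduction to a map on $B(\ell^2\Lambda)$.** For $f\in\ell^\infty(I)$, define $\tilde f\in\ell^\infty(\mathcal G_0)$ by
$$\tilde f(xg)=\frac1{|x|}\sum_i\ell(x_i)f(i)\quad(x\ne0),\qquad\tilde f(g)=f(g\cdot e).$$
As multiplication operators, $\widetilde{g\cdot f}=u_g\tilde fu_g^*$ for $g\in G$. Moreover,
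$$|\tilde f(yy')-\tilde f(y)|\le2\|f\|\,|y'|/|y|\qquad\text{if }|y|>|y'| .\tag{5.1}$$

Let $\tilde f$ act entrywise on the space of rows $\mathcal L=L^2(M_{1,d}(M_0))$. Normalize the $2$-norm of all matrices by the same factor, so that the $v_s$ are unit vectors. Define contractions
$$U_l:\ell^2\Lambda=pL^2(M_d(M_0))p\to\mathcal L,\qquad U_l\xi=w_l^*\xi,$$
and put $f_{lm}=U_l^*\tilde fU_m\in B(\ell^2\Lambda)$. Write $\varrho(b)$ for right multiplication by $b$. The $U_l$ intertwine the operators $\varrho(b)$, $b\in L\Lambda$. Also, $U_l^*U_m=w_lw_m^*$, and $aU_m=\sum_jU_j\,w_jaw_m^*$ for $a\in M_0$.

It suffices to find a unital completely positive map $\Theta$ on $B(\ell^2\Lambda)$ that extends $\Delta_\Lambda$ and sends every $f_{lm}$ into $L\Lambda\bar\otimes\mathcal R^r$. Such a map is $L\Lambda$-bimodular, so (2.1) and the identities above show that
$$\Xi(f)=\sum_{l,m}Z_l^*\,\Theta(f_{lm})\,Z_m$$
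has the required properties.

Define the unitary $\mathcal V\in L\Lambda\bar\otimes\ell^\infty(\Lambda)$ by $\mathcal V(v_s\otimes v_t)=v_{ts}\otimes v_t$. The homomorphism
$$\hat\Delta:B(\ell^2\Lambda)\to L\Lambda\bar\otimes B(\ell^2\Lambda),\qquad\hat\Delta(Y)=\mathcal V(1\otimes Y)\mathcal V^*,$$
extends $\Delta_\Lambda$. A computation on basis vectors gives
$$\mathcal V^*(1\otimes\varrho(v_h))\mathcal V=v_h^*\otimes\varrho(v_h)\qquad(h\in\Lambda).\tag{5.2}$$

**Step 2: $S$ amenable.** Then $\mathcal R^r$ is injective. Extend the inclusion $L\Lambda\subset\mathcal R^r$ to a unital completely positive map $E:B(\ell^2\Lambda)\to\mathcal R^r$. Take $\Theta=(\mathrm{id}\otimes E)\circ\hat\Delta$. Here $\mathrm{id}\otimes E$ is defined entrywise on $\Lambda\times\Lambda$ matrices, which does not require $E$ to be normal.

**Step 3: $S$ nonamenable.** The group of all $x\in\mathcal H_0$ supported on the fixed point set of $S$ is infinite. For infinite $H$, this follows from $|F|\ge\kappa$. For finite $H$, translate $F$ so that $e\in F$. Then $S$ is the diagonal copy of $C_\Gamma(F)$, and its fixed point set $C_\Gamma(C_\Gamma(F))$ is infinite by (B).

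Proposition 4.1 therefore provides unitaries $a_n$ in the center of $D$ such that $\Delta(a_n)$ escapes.

Since $LS$ is diffuse, we may conjugate $p$ into $M_d(LS)$. This changes $Z$ and the $w_l$, but not $\Delta$. The center of $D$ lies in $A_0$ by [BV, Proposition 6.1(c)], and $(\operatorname{Tr}\otimes E_{A_0})(p)=r1$. So $p$ has central support $1$ in $M_d(D)$. Hence $\mathcal R^r$ acts faithfully on $\ell^2\Lambda$, as the commutant of $\varrho(D^r)$, where $D^r=pM_d(D)p$.

The unitaries $b_n=a_np\in L\Lambda$ commute with $D^r$. Define
$$\Theta(Y)=\lim_{n\to\omega}(1\otimes\varrho(b_n))^*\,\hat\Delta(Y)\,(1\otimes\varrho(b_n))\qquad\text{(weakly)}.$$
This map extends $\Delta_\Lambda$. It remains to show that $\Theta(f_{lm})$ commutes with $1\otimes\varrho(D^r)$.

Fix $s,t,s',t'\in\Lambda$, and put $\eta_n=v_s\otimes v_tb_n$ and $\eta_n'=v_{s'}\otimes v_{t'}b_n$. It suffices to prove that
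$$\big\langle[\hat\Delta(f_{lm}),1\otimes\varrho(b)]\eta_n,\eta'_n\big\rangle\to0\qquad\text{for all }b\in L\Lambda .\tag{5.3}$$
This expression is bounded by $2\|f\|\|b\|_2$, so we may take $b=v_h$. Put $\zeta_n=\mathcal V^*\eta_n$ and $\zeta'_n=\mathcal V^*\eta'_n$. By (5.2), the expression equals
$$\big\langle\big(v_h^*\otimes U_l^*[\tilde f,\varrho(v_h)]U_m\big)\zeta_n,\zeta_n'\big\rangle .\tag{5.4}$$

Write $v_tb_n=\sum_\sigma c_n(\sigma)v_\sigma$. Then $\zeta_n=\sum_\sigma c_n(\sigma)\,v_{\sigma^{-1}s}\otimes v_\sigma$. For every bounded operator $Y:\ell^2\Lambda\to\mathcal L$, we get
$$\|(1\otimes Y)\zeta_n\|^2=\sum_\sigma|c_n(\sigma)|^2\|Yv_\sigma\|^2=\|(1\otimes Y)\Delta_\Lambda(v_tb_n)\|^2 .$$
This has two consequences, which also hold for $\zeta_n'$.

- (i) $\|(1\otimes\varrho(b)U_m)\zeta_n\|\le\|b\|_2$ for all $b\in M_d(M_0)$.
- (ii) $\|(1\otimes P_LU_m)\zeta_n\|\to0$ for all $L$, because $\Delta_\Lambda(v_tb_n)=Z\Delta(v_t)\Delta(a_n)Z^*$ escapes.

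Let $b'\in M_d(\mathbb C\mathcal G_0)$. By (i), replacing $\varrho(v_h)$ by $\varrho(b')$ changes (5.4) by at most $2\|f\|\|v_h-b'\|_2$. By (5.1), $\|[\tilde f,\varrho(b')](1-P_L)\|\to0$ as $L\to\infty$. So by (ii), the modified expression tends to $0$. Letting $b'\to v_h$ in $2$-norm proves (5.3). ∎

**Corollary 5.2.**

1. *If $F\subset I$ is finite and $|F|\ge\kappa$, then $\Delta(LG)\not\prec\mathcal Q\bar\otimes(A\rtimes\operatorname{Stab}F)$.*
2. *The set $\{\Delta(u_g):g\in G\}$ is short. That is, condition (a) holds.*

*Proof.* (1) Otherwise, $\Delta(LG)'\cap\mathcal N_{G/\operatorname{Stab}F}$ contains a nonzero projection of finite trace. Composing the associated state with $\Xi$ gives an invariant mean on $\Gamma$, which is impossible.

(2) We use Popa's spectral gap argument [Po2], truncated as in [BV, Theorem 3.1]. Let $J$ be the $G$-set of finite subsets of $I$ with at least $\kappa$ elements. The pointwise stabilizer of $F\in J$ has finite index in its setwise stabilizer. Averaging over the finite fibers gives an $\mathcal M$-bimodular conditional expectation $\mathcal N_{G/\operatorname{Stab}F}\to\mathcal N_{G\cdot F}$. Applying Proposition 5.1 to each orbit, we get a unital positive map $\Xi:\ell^\infty(I)\to\mathcal N_J$ with the same equivariance.

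Decompose
$$L^2(\widetilde{\mathcal M}_k)=\bigoplus_{F\subset I\text{ finite}}\big(L^2(\widehat H,\mu_k)\ominus\mathbb C1\big)^{\otimes F}\otimes L^2(\mathcal M),$$
and let $\Pi$ be the projection onto the summands with $F\in J$. It is $\mathcal M$-bimodular. By Fell absorption, $\mathcal N_J$ acts on the range of $\Pi$. This action extends the left action of $\mathcal M$ and commutes with the right action.

We claim that
$$\sup_{g\in\Gamma_2}\|\Pi\alpha_k(\Delta(u_g))\|_2\to0\qquad\text{as }k\to\infty .\tag{5.5}$$
If not, then along a subsequence there are $g_k\in\Gamma_2$ such that the vectors $\xi_k=\Pi\alpha_k(\Delta(u_{g_k}))$ have norm bounded below. For $V=\Delta(u_g)$ with $g\in\Gamma_1$,
$$\|V\xi_k-\xi_kV\|\le2\|\alpha_k(V)-V\|_2\to0 .$$
Any limit point of the states $f\mapsto\langle\Xi(f)\xi_k,\xi_k\rangle/\|\xi_k\|^2$ is then a $\Gamma_1$-invariant mean on $I$. This contradiction proves (5.5).

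We have $\|\Pi\alpha_k(b)\|_2^2=\sum_y\psi_k(y)\|b_y\|_2^2$. Here $\psi_k(xg)$ is the probability that at least $\kappa$ events occur in an independent family with probabilities $1-\hat\mu_k(x_i)^2$, $i\in I$.

Fix $k$, and suppose $\psi_k(xg)<1/2$. Then $|\operatorname{supp}x|$ is bounded in terms of $k$, and fewer than $\kappa$ coordinates of $x$ lie outside the finite support of $\hat\mu_k$. For $x\in\mathcal H_0$, this bounds $|x|$. That is clear if $H$ is finite or $\kappa=1$. In the remaining case there is at most one exceptional coordinate, and the other coordinates determine it modulo the finite group $H_0$.

Since $\Delta(u_g)$ has Fourier support in $\mathcal G_0$, (5.5) shows that $\{\Delta(u_g):g\in\Gamma_2\}$ is short. The same argument applies to $\Gamma_1$, and products of short sets are short. ∎

## 6. Locating the relative commutant

We view $\mathcal M$ as a corner of $M_d(L\mathcal G^2)$, where $\mathcal G^2=H^{(I\sqcup I)}\rtimes G^2$. By symmetry, a short or tight subset of $\Delta(M_0)$ has the same property in the first leg. It is therefore short or tight with respect to $\mathcal G^2$.

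**Lemma 6.1.** $\Delta(LG)\prec L(G^2)$.

*Proof.* For finite $F\subset I\sqcup I$, put $D_F=(A\bar\otimes A)\rtimes\operatorname{Stab}F$. We have $\Delta(LG)\prec D_\emptyset$. By Corollary 5.2(1) and symmetry, $\Delta(LG)\prec D_F$ forces $|F|\le2\kappa-2$. Choose a maximal such $F$, and take $\theta$ as in (I1).

The unitaries $\theta(\Delta(u_g))$ form a short group. By maximality, $\theta(\Delta(LG))\not\prec_{D_F} D_{F\cup\{i\}}$ for $i\notin F$. Apply (I2) to the action of $\operatorname{Stab}F$ on the complement of $F$, with $N=M_m(L(H^{F}))$. It gives
$$\Delta(LG)\prec L(H^F\times\operatorname{Stab}F).$$

Apply (I1) to this intertwining. Again the image of $G$ is a short group. Since $\ell$ is proper, this group is uniformly concentrated on finitely many cosets of $\operatorname{Stab}F$. By Popa's criterion, $\Delta(LG)\prec L(\operatorname{Stab}F)\subset L(G^2)$. ∎

The next proof uses the clustering idea of [Po1, II] and [Io2].

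**Proposition 6.2.** *We have $C\prec\mathcal Q\bar\otimes A$. That is, condition (b) holds.*

*Proof.* **Step 1: large Fourier coefficients.** Take $v$ and $\theta$ as in (I1) for the intertwining of Lemma 6.1. There is $x\in\mathcal H_0\setminus\{0\}$ with
$$b:=v^*\Delta(u_x)v\neq0 .$$
Otherwise, the conjugates of the left support of $v$ by the $\Delta(u_x)$ would be infinitely many orthogonal projections of the same trace.

Let $g_n\to\infty$ in $\Gamma_1$, and put $X_n=\Delta(u_{g_n}u_xu_{g_n}^*)\in\Delta(A_0)$. This sequence is weakly null. It is short by Corollary 5.2, and therefore tight by Proposition 3.4. With $\theta_n=\theta(\Delta(u_{g_n}))$, the sequence
$$Y_n=v^*X_nv=\theta_nb\,\theta_n^*$$
is tight with respect to $\mathcal G^2$, and $\|Y_n\|_2=\|b\|_2$.

We can therefore choose a finite set $K\subset G^2$ and a matrix $b'$ over $\mathbb C\mathcal G^2$ such that $Y_n'=P_{\mathcal H^2K}(\theta_nb'\theta_n^*)$ satisfies $\|Y_n-Y_n'\|_2\le\|b\|_2/2$ for all $n$. Then
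$$|\langle Y_n,Y_n'\rangle|\ge\|b\|_2^2/2 .$$

For $a,a'\in L(G^2)$ and $x'\in\mathcal H^2$, we have $au_{x'}a'=\sum_{h,h'}a_ha'_{h'}\,u_{h\cdot x'}u_{hh'}$. On each coset of $\mathcal H^2$, the Fourier coefficients of this element have $\ell^1$-norm at most $\|a\|_2\|a'\|_2$. So the Fourier coefficients of the entries of $Y_n'$ are bounded in $\ell^1$, uniformly in $n$.

It follows that the largest Fourier coefficient of $Y_n$ is bounded away from $0$. Approximating $v$ by a matrix over $\mathbb C\mathcal G^2$, we see that the same holds for $X_n$. Passing to the second leg, we find $y_n\in\mathcal G$ with
$$\inf_n\|(X_n)_{y_n}\|_2>0 .$$

By Lemma 2.2(1), $y_n\to\infty$. By tightness and shortness, we may pass to a subsequence with $y_n=x_nk$, where $k\in G$ is fixed and $|x_n|$ is bounded. Since $\ell$ is proper, there are points $i_n\in\operatorname{supp}x_n$ with $i_n\to\infty$.

**Step 2: a lamp at infinity.** Put $y=(y_n)\in\mathcal G^\omega$. Let $\Omega$ be the set of points of $I^\omega\setminus I$ that lie in $\prod_\omega\operatorname{supp}x_n$. It is finite and nonempty. Let $S<G$ be the stabilizer of a point of $\Omega$. Both $\Gamma_1$ and $\Gamma_2$ act freely on $I^\omega$, so they intersect $S$ trivially.

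Put $\mathcal G_y=\mathcal G\cap y\mathcal Gy^{-1}$. If $x'g\in\mathcal G_y$, then $g\cdot x_n-x_n$ is constant along $\omega$, so $g$ permutes $\Omega$. Thus $\mathcal G_y$ is covered by finitely many cosets of $\mathcal H\rtimes S$.

Let $\mathcal E\subset L^2(\mathcal M^\omega)$ be the closed span of the mutually orthogonal subspaces $\mathcal Q^\omega u_{y'}$, $y'\in\mathcal Gy\mathcal G$. It is an $\mathcal M$-subbimodule. By Step 1, the projection of $(X_n)$ onto $\mathcal E$ is nonzero. This projection commutes with $C$, because every $X_n$ does.

Suppose that $C\not\prec\mathcal Q\bar\otimes(A\rtimes S)$. Then there are unitaries $c_m\in C$ with $\|P_{\mathcal HgSh}c_m\|_2\to0$ for all $g,h\in G$. For $y',y''\in\mathcal Gy\mathcal G$, the set $T=\{t\in\mathcal G:ty'\in y''\mathcal G\}$ is a two-sided translate of $\mathcal G_y$. So for $a,a'\in\mathcal Q^\omega$,
$$|\langle c_m\,au_{y'},\,a'u_{y''}c_m\rangle|\le\|a\|\,\|a'\|\,\|P_Tc_m\|_2\to0 .$$
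Thus $\operatorname{Ad}c_m\to0$ weakly on $\mathcal E$. This is impossible, since $\mathcal E$ contains a nonzero $C$-central vector.

Hence $C\prec\mathcal Q\bar\otimes(A\rtimes S)$. The unitaries $\Delta(u_t)$, $t\in\mathcal G_0$, normalize $C$. Proposition 3.3 now gives $C\prec\mathcal Q\bar\otimes A$. ∎

**Proof of Theorem C.** Lemma 2.1, Corollary 5.2(2) and Proposition 6.2 verify all the hypotheses of the reduction theorem. ∎
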